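# Almost every pattern is easier to find in a random permutation than the increasing one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z_{n,\tau}$ be the number of occurrences of a pattern $\tau\in S_k$ in a uniformly random permutation of length $n$. The mean of $Z_{n,\tau}$ does not depend on $\tau$. The increasing pattern first appears at $n\sim k^2/4$, and Alon conjectured that all patterns are present at that length. We prove that almost all of them are present strictly earlier. There are a constant $c_0<\frac14$ and sets $\mathcal Q_k\subset S_k$ with $|\mathcal Q_k|/k!\to1$ such that a random permutation of length $c_0k^2$ contains every member of $\mathcal Q_k$, with probability tending to one. We also show that no pattern is likely to be present at length $0.19k^2$.

The main step is a second moment estimate for the number of fixed points of an optimization procedure whose cost has the same law as in Ulam's problem.

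## 1. Introduction and Statement of Results.

Write $S_n$ for the set of permutations of $\{1,\dots,n\}$, and let $\sigma\in S_n$ be uniformly distributed. Ulam's problem concerns the length $L_n$ of the longest increasing subsequence of $\sigma$. Logan and Shepp [13] and Vershik and Kerov [17] proved that $L_n/\sqrt n\to2$ in probability. Equivalently, an increasing subsequence of length $k$ first appears when $n\sim k^2/4$.

The same question can be asked about any other order. An *occurrence* of a pattern $\tau\in S_k$ is a subsequence of $\sigma$ whose entries are in the same relative order as those of $\tau$. Let $Z_{n,\tau}$ be the number of occurrences, and say that $\sigma$ *contains* $\tau$ if $Z_{n,\tau}>0$. For instance, the pattern $132$ occurs four times in $25143$, as $254$, $253$, $243$ and $143$. Whatever $\tau$ is,
$$
EZ_{n,\tau}=\frac{\binom nk}{k!},\qquad\text{which equals }(ce^2+o(1))^k\text{ when }n\sim ck^2. \tag{1.1}
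$$

For the increasing pattern, Pinsky [15] calculated the second moment of $Z_{n,\tau}$ and proved a law of large numbers for $k=o(n^{2/5})$. He later showed [16] that this law fails for $k=n^l$ with $l>\frac49$. So Chebyshev's inequality stops working long before $k$ reaches the order $\sqrt n$, and the constant $\frac14$ comes from the special structure of increasing sequences.

Alon conjectured (see [3]) that a random permutation of length $(\frac14+o(1))k^2$ contains every pattern of length $k$. He and Kwan [9] proved this with $2000k^2\log\log k$ in place of $k^2/4$. They also showed that length $20k^2$ suffices for a fixed family consisting of almost all patterns, and they expected that new ideas would be needed to bring the constant $20$ down to $\frac14$. Our main theorem brings it below $\frac14$.

**Theorem 1.** *There are a constant $c_0<\frac14$ and sets $\mathcal Q_k\subset S_k$, with $|\mathcal Q_k|\ge(1-e^{-k^{2/3}})k!$ for large $k$, such that if $n_k\ge c_0k^2$, then*
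$$
\lim_{k\to\infty}P\big(Z_{n_k,\tau}>0\ \text{ for all }\tau\in\mathcal Q_k\big)=1 .
$$

By (1.1), the mean is exponentially large as soon as $c>e^{-2}=0.135\ldots$. The next result shows that no pattern appears close to that point.

**Theorem 2.** *There is a constant $C$ such that if $n\le0.19k^2$, then*
$$
\max_{\tau\in S_k}P(Z_{n,\tau}>0)\le C(0.99)^{k/2}.
$$

Let $D_{n,k}$ denote the proportion of the patterns of length $k$ that are contained in $\sigma$, and put $\gamma=c_0^{-1/2}-2>0$.

**Corollary 1.** *Let $k_n\to\infty$.*

*i. If $k_n\le(2+\gamma)\sqrt n$, then $D_{n,k_n}\to1$ in probability. If $k_n\ge2.3\sqrt n$, then $D_{n,k_n}\to0$ in probability.*

*ii. If $k_n\sim c\sqrt n$ with $2<c<2+\gamma$, then with probability tending to one $\sigma$ contains almost every pattern of length $k_n$, but has no monotone subsequence of that length.*

Thus Alon's conjecture holds for almost all patterns, with room to spare. Theorem 1 makes no ass{}ertion about the patterns outside $\mathcal Q_k$. The gap $\frac14-c_0$ given by the proof is very small, and the correct constant is not identified.

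Here is the idea of the proof. Represent $\sigma$ by a planar Poisson process. Suppose that for each position $i$ we were told in advance the height $b_i$ of the point that will play the value $\tau(i)-1$. We could then choose one point for each position, in left-to-right order and above these heights, so as to minimize the total overshoot. This optimization turns out to have the same law as Ulam's problem, so it leads to the constant $\frac14$.

However, the heights $b_i$ are themselves produced by the optimization, and for a typical $\tau$ the dependence is thoroughly circular. We therefore look for a fixed point. The expected number of fixed points is of order one. Their second moment is controlled by the following general estimate.

Consider a set $\mathcal U$ of $N$ *units* and an ordered list of $N$ *slots*. Each unit and each slot is of one of $\nu$ kinds, and there are equally many units and slots of each kind. Let $(U_1,\dots,U_N)$ be a uniformly random placement of the units in slots of their own kind.

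**Proposition 1.** *Let $\mathcal B$ be a finite set. For each $b\in\mathcal B^{\mathcal U}$ and each $t\le N$, let $\phi_{b,t}$ be an arbitrary nonrandom function. Let $Y$ be the number of $b\in\mathcal B^{\mathcal U}$ satisfying*
$$
b(U_t)=\phi_{b,t}(U_1,\dots,U_{t-1}),\qquad t=1,\dots,N. \tag{1.2}
$$
*Then $EY^2\le(N+1)^{\nu|\mathcal B|^2}$.*

The dependence of $\phi_{b,t}$ on $b$ is unrestricted, so no stability property of the optimization is needed. The proposition yields a fixed point with probability $e^{-o(k)}$, which we then amplify. A local modification of the optimization gives the strict inequality $c_0<\frac14$.

**Open Question.** *Is there a constant $c_*$ such that $D_{ck^2,k}$ tends to $0$ for $c<c_*$ and to $1$ for $c>c_*$? If so, then $0.19\le c_*<\frac14$. What is its value?*

Theorem 2 is proved in section 2 and Theorem 1 in section 3. The key input to Theorem 1 is Lemma 1, which is proved in section 4. The two lemmas on the optimization problem that are used there are proved in section 5.

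We mention the other work closest to ours.

- Altschuler, Dubroff and Tikhomirov [2] study optimal *online* embedding, for which a typical pattern needs a length close to $k^2/2$. They note that the offline problem at length $(\frac14+o(1))k^2$ is open even for one pattern at a time.
- Eriksson, Eriksson, Linusson and Wästlund [6] constructed special permutations of length $(\frac14+o(1))k^2$ containing almost all patterns. By Theorem 1, a random permutation does better.
- Chroman, Kwan and Singhal [4] showed that every permutation containing almost all patterns has length at least $(1.000076/e^2)k^2$. Theorem 2 uses, as they do, the fact that most occurrences are redundant.
- Further moment calculations for the increasing pattern are in [10].

Three ingredients below are borrowed. The scanning of shifted threads in section 3 is due to He and Kwan [9] and, in another context, to Cibulka and Kynčl [5]. Lemma 2 is a version of the online biasing of random processes in [12] and [7]. Lemma 4 rests on Hammersley's process [1]. Counting fixed points by moments is in the spirit of the work on kernels of random digraphs [8].

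We end this section by proving Corollary 1 and Proposition 1.

**Proof of Corollary 1.** The first statement of part (i) follows from Theorem 1. The second follows from Theorem 2 and Markov's inequality, since $2.3^{-2}<0.19$. Part (ii) follows from part (i) and the limit $L_n/\sqrt n\to2$, applied to $\sigma$ and to its reversal. $\square$

**Proof of Proposition 1.** Fix $b,b'\in\mathcal B^{\mathcal U}$. Give the unit $U$ the label $(\text{kind of }U,\ b(U),\ b'(U))$, and let $n_\lambda$ be the number of units with label $\lambda$.

Suppose that a placement satisfies (1.2) for both $b$ and $b'$. Then the label of $U_t$ is determined by $U_1,\dots,U_{t-1}$. Hence the placement can be recovered from the order in which the units of each label are used, and there are at most $\prod_\lambda n_\lambda!$ such placements.

Let $N_1,\dots,N_\nu$ be the numbers of units of the various kinds. We have shown that $b$ and $b'$ both satisfy (1.2) with probability at most $\prod_\lambda n_\lambda!/\prod_jN_j!$. The number of pairs $(b,b')$ with given counts $(n_\lambda)$ is exactly the reciprocal of this quantity. So each vector of counts contributes at most $1$ to $EY^2$, and there are at most $(N+1)^{\nu|\mathcal B|^2}$ such vectors. $\square$

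## 2. Proof of Theorem 2.

All Poisson processes in this paper have unit intensity. Given the number of its points in a rectangle, such a process defines a uniformly random permutation.

Let $S=0.436k$. Since $0.436^2>0.19$, for large $k$ the square $[0,S]^2$ holds at least $n$ points with probability at least $\frac12$. It therefore suffices to bound the probability $P_\tau$ that the points in this square contain $\tau$.

If they do, take an occurrence $(x_i,y_i)_{i\le k}$, with $x_1<\dots<x_k$, for which $\sum y_i$ is least. Put $x_0=0$ and $\xi_i=x_i-x_{i-1}$. Let $\eta_i$ be the vertical distance from $(x_i,y_i)$ to the next lower point of the occurrence, or to the axis if there is none. For $i<k$, the rectangle
$$
(x_{i-1},x_{i+1})\times(y_i-\eta_i,\,y_i)
$$
is empty, because any point in it could replace $(x_i,y_i)$. These rectangles are disjoint. By the Mecke formula, the expected number of occurrences whose rectangles are all empty is the integral, over the positions of the occurrence, of the probability that they are empty. Thus
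$$
P_\tau\le\int_{\sum\xi_i\le S,\ \sum\eta_i\le S}\ \prod_{i=1}^{k-1}e^{-\eta_i(\xi_i+\xi_{i+1})}\,d\xi\,d\eta .
$$

For $\theta>0$, multiply the integrand by $\exp\big(\theta(2S-\sum\xi_i-\sum\eta_i)\big)\ge1$, drop the two constraints, and integrate out $\eta$. This gives
$$
P_\tau\le\theta^{-1}e^{2\theta S}\langle f,\mathcal K^{k-1}f\rangle, \tag{2.1}
$$
where $f(\xi)=e^{-\theta\xi/2}$ and $\mathcal K$ is the operator on $L^2(0,\infty)$ with kernel $f(\xi)f(\xi')/(\theta+\xi+\xi')$. The square of its Hilbert–Schmidt norm is
$$
\int_0^\infty\frac{t\,e^{-\theta^2t}}{(1+t)^2}\,dt=(1+\theta^2)e^{\theta^2}E_1(\theta^2)-1,
$$
where $E_1(z)=\int_z^\infty e^{-t}t^{-1}dt$ is the exponential integral.

Take $\theta=\frac32$. Since $E_1(\frac94)=0.034762\ldots$, the last expression equals $0.07189\ldots<0.072$. Hence (2.1) gives $P_\tau\le C(0.072\,e^{2.616})^{k/2}$, and $0.072\,e^{2.616}<0.99$. $\square$

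## 3. Proof of Theorem 1.

From now on $k$ is large, $m$ is an integer with $m\sim\log^{10}k$, and $\ell=m^3$. We assume that $2\ell$ divides $k$; this assumption is removed at the end of the section. Divide the positions $1,\dots,k$ into $K=k/m$ *runs* of $m$ consecutive positions. Divide the values $1,\dots,k$ into $k/\ell$ *blocks* of $\ell$ consecutive values.

Two small absolute constants $\kappa$ and $\delta$ will be fixed in section 4, with $\delta\le\kappa/8$ and $\delta$ a negative power of $2$. Put
$$
w=\frac m{2\delta}+m,\qquad R=\frac{8m\ell}\delta,\qquad a=\frac k\ell\log k . \tag{3.1}
$$

A *frame* of height $M$ is a partition of $\{1,\dots,M\}$ into $k/\ell$ nonempty intervals, each of length at most $R$. These intervals are assigned to the blocks in increasing order. We write $I(v)$ for the interval assigned to the block of the value $v$.

Given a frame and a pattern $\tau$, we define a *decoupled model*. Each position $i$ has its own $0$–$1$ array $A_i$, with rows indexed by $I(\tau(i))$ and columns indexed by $1,\dots,w$. All entries of all the arrays are independent, and each equals $1$ with probability $1-e^{-\delta^2}$. Let $\mathcal E_\tau$ be the event that there are

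- a strictly increasing map $g$ with $g(v)\in I(v)$ for all $v$, and
- columns $c_1,\dots,c_k$, strictly increasing along each run,

such that $A_i(g(\tau(i)),c_i)=1$ for all $i$. The following key estimate is proved in the next section.

**Lemma 1.** *For large $k$ there is a frame of height $M\le(1-\kappa)k/(2\delta)$ such that the set*
$$
G=\{\tau\in S_k:P(\mathcal E_\tau)\ge e^{-a}\}
$$
*satisfies $|G|\ge e^{-a}k!$.*

Fix this frame. We need two more lemmas. The first lets us force an unlikely increasing event by making few interventions.

Let $X_1,\dots,X_K$ be independent finite collections of independent nondegenerate Bernoulli variables. Let $\mathcal E$ be an increasing event depending on them. We produce values $\hat X_1,\dots,\hat X_K$ in turn, as follows. Step $s$ may be declared *blocked*, in any way that depends only on the past. In that case $\hat X_s=\mathbf 1$, the value consisting entirely of ones. Otherwise we receive a fresh sample of $X_s$, and we either *keep* it as $\hat X_s$ or *replace* it by $\hat X_s=\mathbf 1$.

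**Lemma 2.** *Suppose that $P(\mathcal E)\ge e^{-a}$, and let $0<\beta<1$. There is a rule for keeping and replacing under which $(\hat X_1,\dots,\hat X_K)$ always lies in $\mathcal E$, and the number $N$ of replacements satisfies*
$$
P(N\ge\beta K)\le\exp(a-\beta^2K/32).
$$

**Proof.** Let $p_s=P(\mathcal E\mid X_1=\hat X_1,\dots,X_s=\hat X_s)$. At step $s$, let $\rho(x)$ be the value that $p_s/p_{s-1}$ would take if $\hat X_s=x$. Then $E\rho(X_s)=1$ and $\rho(\mathbf 1)=\max\rho\ge1$.

Put $\theta=\beta/8$. If $\rho(\mathbf 1)\ge1+\theta$, replace the sample. Otherwise keep it if and only if $\rho(X_s)\ge1-\theta$. Under this rule $p_s$ stays positive, so $p_K=1$.

Let $J_s$ be the indicator of a replacement at step $s$, and let $\hat\rho=\rho(\hat X_s)$. We claim that, conditionally on the past,
$$
E\big[(1+\theta)^{J_s}/\hat\rho\big]\le1+2\theta^2. \tag{3.2}
$$
This is clear if the step is blocked or if $\rho(\mathbf 1)\ge1+\theta$. In the remaining case $|\hat\rho-1|\le\theta$, so $1/\hat\rho\le2-\hat\rho+2\theta^2$. A replacement raises $\rho$ by at least $\theta$, so $E\hat\rho\ge1+\theta EJ_s$. Also $\hat\rho\ge1$ when $J_s=1$. Therefore the left side of (3.2) is at most $E[1/\hat\rho]+\theta EJ_s\le1+2\theta^2$.

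Iterating (3.2) gives $E(1+\theta)^N\le e^{a+2\theta^2K}$. The lemma now follows from Markov's inequality and the bound $\log(1+\theta)\ge\theta/2$. $\square$

Put $T=\lceil m\log^8k\rceil$. Let $\mathcal Q_k$ be the set of $\tau\in S_k$ with the following three properties.

(a) $\tau$ differs from some $\tau'\in G$ in at most $4\sqrt{ak}$ positions.

(b) At most $k^{9/10}$ runs contain two positions whose values under $\tau$ lie in the same block.

(c) For each $1\le\Delta<T$, there are no sequences $i_1<\dots<i_u$ and $i_1'<\dots<i_u'$, with $u\ge k^{2/3}$, such that $I(\tau(i_j))+\Delta R$ meets $I(\tau(i_j'))$ for every $j$.

**Lemma 3.** *For large $k$, $|\mathcal Q_k|\ge(1-e^{-k^{2/3}})k!$.*

**Proof.** Let $\tau$ be uniform. We use the bounded differences inequality on $S_k$ (see [14]): if $f$ changes by at most $2$ under a transposition, then $P(|f-Ef|\ge t)\le2e^{-t^2/(8k)}$.

First let $f$ be the Hamming distance to $G$. Since $P(f=0)\ge e^{-a}$, we get $Ef\le3\sqrt{ak}$. So (a) fails with probability at most $2e^{-a/8}$.

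Next let $f$ be the number of runs counted in (b). Then $Ef\le K\binom m2\frac{\ell-1}{k-1}\le m\ell$. So (b) fails with probability at most $2\exp(-k^{4/5}/32)$.

Finally, suppose that (c) fails for some $\Delta$. We have $i_j\ne i_j'$, because the intervals have length at most $R$. Each pair $(i_j,i_j')$ shares an index with at most two other pairs. We can therefore select $u'=\lceil k^{2/3}/3\rceil$ pairs whose indices are all distinct. Given $\tau(i_j)$, at most $R\ell$ values of $\tau(i_j')$ satisfy the condition in (c). Hence (c) fails with probability at most
$$
T\binom k{u'}^2\Big(\frac{R\ell}{k-2u'}\Big)^{u'}=\exp\big(-(\tfrac19+o(1))k^{2/3}\log k\big).
$$
The three bounds add up to less than $e^{-k^{2/3}}$. $\square$

We now prove the theorem. Take a Poisson process in the positive quadrant and divide the quadrant into $\delta\times\delta$ cells. Form the $0$–$1$ matrix that records which cells are occupied, and keep only its first $M+TR$ rows. Group its columns into consecutive *slabs* of $w$ columns each. Put
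$$
\beta=\log^{-3}k,\qquad r=\lceil\log^2k\rceil,\qquad K^*=\lceil K+2r\beta K\rceil=(1+o(1))K .
$$
Let $\mathcal A$ be the event that no row has $r$ consecutive zeros within the first $K^*$ slabs. Then $P(\mathcal A^c)=O(k^2e^{-\delta^2r})\to0$.

Fix $\tau\in\mathcal Q_k$, and let $\tau'$ be as in (a). We apply Lemma 2 to the event $\mathcal E_{\tau'}$, taking for $X_s$ the collection of arrays $A_i$ with $i$ in the $s$-th run. We do this $T$ times in succession. The attempt numbered $t\in\{0,\dots,T-1\}$ is called *thread* $t$.

Each thread starts at the first slab. At step $s$, the cells *required* by thread $t$ are those in its current slab and in the rows $I(\tau(i))+tR$, for $i$ in the $s$-th run. The step is declared blocked in any of the following cases:

1. $\tau$ and $\tau'$ differ on the run;
2. two positions of the run have values in the same block;
3. a required cell has been read by an earlier thread.

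If the step is not blocked, the thread reads the required cells. They form a fresh sample of $X_s$, which the thread keeps or replaces according to Lemma 2. If the step is blocked or the sample is replaced, the thread *reserves* the next $r$ slabs without reading them. In every case it then moves to the first slab that it has neither visited nor reserved.

We bound the number of blocked steps. Consider the steps of thread $t$ that require a cell read by a given thread $t'<t$. Each such step provides positions $i$ and $i'$ for which $I(\tau(i))+(t-t')R$ meets $I(\tau(i'))$. Both threads treat the runs in order and move to a new slab at every step. So these pairs $(i,i')$ increase strictly in both coordinates, and by (c) there are fewer than $k^{2/3}$ of them. Together with (a) and (b), this shows that the number of blocked steps of a thread is at most
$$
4\sqrt{ak}+k^{9/10}+Tk^{2/3}=O(K\log^{-9/2}k)\le\beta K .
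$$

Call a thread *successful* if it makes fewer than $\beta K$ replacements. A successful thread stays within the first $K^*$ slabs. Since $a=o(\beta^2K)$, Lemma 2 shows that each thread is unsuccessful with probability at most $\exp(-\beta^2K/64)$, conditionally on everything read by earlier threads. Thus all $T$ threads are unsuccessful with probability at most
$$
\exp(-T\beta^2K/64)\le\exp(-k\log^2k/64)=o(1/k!).
$$
It follows that, with probability tending to one, $\mathcal A$ holds and every $\tau\in\mathcal Q_k$ has a successful thread.

Suppose that $\mathcal A$ holds and that thread $t$ is successful for $\tau$. The values $\hat X_s$ produced by this thread lie in $\mathcal E_{\tau'}$. Let $g$ and $(c_i)$ witness this. We place position $i$ in row $g(\tau(i))+tR$, and choose its column as follows.

- If the sample for its run was kept, then $\tau=\tau'$ on that run. Column $c_i$ of the slab that was read has a $1$ in the desired row.
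- Otherwise the run has $rw\ge rm$ reserved columns. We allot $r$ consecutive columns to each of its positions, in order. By $\mathcal A$, each position finds a $1$ in the desired row.

The columns chosen increase strictly with $i$, and the rows increase strictly with $\tau(i)$. So the corresponding Poisson points form an occurrence of $\tau$.

All of these occurrences lie in one rectangle, whose area is
$$
\delta(M+TR)\cdot\delta wK^*\le(1+o(1))\Big(\frac12-\frac\kappa2\Big)\Big(\frac12+\delta\Big)k^2\le\Big(\frac14-\frac{3\kappa}{16}+o(1)\Big)k^2 . \tag{3.3}
$$
Let $c_0=\frac14-\frac\kappa8$. With probability tending to one, the rectangle holds at most $c_0k^2$ points. Adding independent uniform points until there are $n_k$ of them proves the theorem when $2\ell$ divides $k$.

For general $k$, let $m=\lceil\log^{10}k\rceil$, and let $k'$ be the least multiple of $2m^3$ with $k'\ge k$. Define $\mathcal Q_k$ to consist of the patterns formed by the first $k$ entries of the members of $\mathcal Q_{k'}$. Its density in $S_k$ is at least the density of $\mathcal Q_{k'}$ in $S_{k'}$. Since $k'\sim k$, the bound (3.3) is unaffected. $\square$

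## 4. Proof of Lemma 1.

Let $\Pi_1,\dots,\Pi_m$ be independent Poisson processes on $(0,m/2)\times(0,\infty)$, which we call *clouds*. A *chain* is a choice of one point from each cloud, with horizontal coordinates increasing in the index of the cloud. Its *cost* is the sum of the heights of its points. Almost surely there is a unique *optimal chain*, of least cost. Denote it by $(x_j,y_j)_{j\le m}$ and its cost by $\Lambda$, and put $x_0=0$.

Given $h>0$, call an index $p<m$ *movable* if there are points $(x,y)\in\Pi_p$ and $(x',y')\in\Pi_{p+1}$ with
$$
x_{p-1}<x<x'<x_p,\qquad y<5h,\qquad y'<y_{p+1}-h . \tag{4.1}
$$
The next two lemmas are proved in section 5.

**Lemma 4.** *As $m\to\infty$, $\Lambda/m\to\frac12$ in probability and in mean. Moreover, $P(\Lambda>4m)\le(2/e)^m$.*

**Lemma 5.** *There are constants $h,c_1\in(0,1)$, with $h$ a power of $2$, such that for large $m$ the following hold.*

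*i. The expected number of $j$ with $y_j>5h$ is at least $m/2$.*

*ii. The expected number of movable indices is at least $c_1m$.*

Put $\kappa=hc_1/24$, and let $\delta\le\kappa/8$ be a negative power of $2$. Then $h/\delta$ is an integer. For $y>0$ write $[y]=\lceil y/\delta\rceil$, which is the number of the row containing the height $y$.

Let $\tau$ be uniform on $S_k$. Independently of $\tau$, give each position $i$ its own Poisson process $\Pi_i$ on $\mathbb R\times(0,\infty)$. For an integer $b\ge0$, the *cloud of $i$ seen from $b$* is obtained by shifting $\Pi_i$ down by $b\delta$ and restricting it to $(0,m/2)\times(0,\infty)$.

**Units.** Call the positions $i\le k/2$ *left* and the others *right*. Each run is entirely left or entirely right. A left position $p$ and a right position $q$ form a *pair* if $\tau(q)=\tau(p)+1$ and these two values lie in the same block. Distinct pairs are disjoint. A position that belongs to no pair is a *single*.

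The *units* are the pairs and the singles. They are of three kinds: pairs, left singles and right singles. The values of a unit lie in one block, and the units in a block are ordered by their values. Let $\mathcal U$ be the set of units.

**The procedure.** An *input* is a vector $b=(b_U)_{U\in\mathcal U}$ of nonnegative integers. Given $b$, we select a point for each position in three steps.

1. In each left run, take the optimal chain, with the cloud of each position $i$ seen from $b_U$, where $U$ is the unit of $i$. Let $y_i$ be the height of the chosen point in this shifted cloud.
2. Do the same in each right run, with one change. If $q$ belongs to the pair $U=(p,q)$, then its cloud is seen from $b_U+[y_p]$.
3. Perform a *trade* at every left position $p$ with the following properties: $p$ is movable in its run, $p+1$ is a single, and $p$ belongs to a pair $(p,q)$ with $y_q>5h$. The trade replaces the points chosen for $p$ and $p+1$ by two points satisfying (4.1), selected by a fixed rule.

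The *output* $\Gamma(b)=(\Gamma_U(b))_{U\in\mathcal U}$ is defined as follows. For a pair, $\Gamma_U=[y_p]+[y_q]$, with the heights found in steps 1 and 2. For a single, $\Gamma_U=[y]$, where $y$ is the height of its final point in its shifted cloud.

No position takes part in two trades. A trade at $p$ moves two points to the left, into the interval $(x_{p-1},x_p)$. So the horizontal coordinates still increase along each run after all the trades have been made. A trade lowers the output of the single $p+1$ by at least $h/\delta$, and it changes no other output. It leaves the point of $p$ in a lower row than that of $q$, since the new height $y$ of $p$ satisfies $[y]\le5h/\delta<[y_q]$. We conclude that
$$
\begin{gathered}\text{the points of a unit }U\text{ lie in the rows }b_U+1,\dots,b_U+\Gamma_U(b),\\ \text{and for a pair }(p,q)\text{ the row of }p\text{ is below that of }q.\end{gathered} \tag{4.2}
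$$

The output is a function of the set of pairs and of the clouds seen from the levels $b_U$. For any fixed $b$, these shifted clouds are independent Poisson processes. Hence
$$
\text{given }\tau,\text{ the law of }\Gamma(b)\text{ does not depend on }b. \tag{4.3}
$$

**The size of the output.** Take $b=0$. Given $\tau$ and the left clouds, the shifted clouds used in step 2 are again independent Poisson processes. So the optimal chains in the right runs have the law described at the beginning of this section, and they are independent of $\tau$ and of the left clouds.

Fix a left position $p$ that is not the last of its run, and a right position $q$. They form a pair with probability $(1-1/\ell)/(k-1)$. Given this, $p+1$ belongs to a pair with probability at most $\frac12+o(1)$. Thus, with probability at least $1/(3k)$, the positions $p$ and $q$ form a pair and $p+1$ is a single. Summing over $p$ and $q$ and using Lemma 5, we find that the expected number of trades is at least
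$$
\frac1{3k}\cdot\frac{c_1k}2\cdot\frac k4=\frac{\kappa k}h .
$$
Rounding adds at most $\delta$ to each height. So Lemma 4 gives, for large $k$,
$$
E\Big[\delta\sum_U\Gamma_U(0)\Big]\le K\,E\Lambda+\delta k-\kappa k\le\Big(\frac12-\frac{3\kappa}4\Big)k . \tag{4.4}
$$

Call a vector $z=(z_U)$ of positive integers *admissible* if
$$
z_U\le\frac{8m}\delta\ \text{ for all }U,\qquad\text{and}\qquad\delta\sum_Uz_U\le\frac{(1-\kappa)k}2 .
$$
The output satisfies the first condition whenever all the optimal chains have cost at most $4m$. By (4.4), Markov's inequality and Lemma 4,
$$
P(\Gamma(0)\text{ is admissible})\ge\frac\kappa2-K(2/e)^m\ge\frac\kappa3 . \tag{4.5}
$$

**Fixed points.** For a vector $z$, let $B_U(z)$ be the sum of $z_{U'}$ over the units $U'$ that precede $U$ in its block. Call an input $b$ *consistent* if $b=B(\Gamma(b))$. Let $Y$ be the number of consistent inputs in $\{0,\dots,R-1\}^{\mathcal U}$. Let $Y'$ be the number of consistent inputs whose output is admissible. By (3.1), $Y'\le Y$.

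The inputs counted by $Y'$ correspond bijectively to the admissible vectors $z$ with $\Gamma(B(z))=z$. By (4.3),
$$
E[Y'\mid\tau]=\sum_{z\text{ admissible}}P\big(\Gamma(B(z))=z\mid\tau\big)=P(\Gamma(0)\text{ is admissible}\mid\tau).
$$
Hence $EY'\ge\kappa/3$, by (4.5).

For the second moment, condition on all the clouds, on the set of values taken by $\tau$ at left positions, and on the set of pairs. This conditioning determines the whole map $\Gamma$. It also divides the values into slots of three kinds. A slot for a pair consists of a left value followed by a right value in the same block, and every other value is a slot for a left or a right single.

Every placement of the units in slots of their own kind gives a pattern compatible with the conditioning, and every compatible pattern arises in this way. So the placement is conditionally uniform. For a fixed $b$, consistency says that the input of the unit in slot $t$ equals the sum of $\Gamma_{U'}(b)$ over the units $U'$ in the earlier slots of the same block. This condition has the form (1.2). Proposition 1 now gives $EY^2\le(k+1)^{3R^2}$. By the Cauchy–Schwarz inequality,
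$$
P(Y'>0)\ge\frac{(EY')^2}{EY^2}\ge\frac{\kappa^2}9(k+1)^{-3R^2}. \tag{4.6}
$$

**The frame.** For an input counted by $Y'$, define the *height* of a block to be the sum of the outputs of its units. This is an integer between $1$ and $R$. Since $R$ is bounded by a power of $\log k$,
$$
\frac{\kappa^2}9(k+1)^{-3R^2}R^{-k/\ell}\ge2e^{-a}
$$
for large $k$. By (4.6), there is therefore a nonrandom vector $H=(H_1,\dots,H_{k/\ell})$ with the following property. With probability at least $2e^{-a}$, some input counted by $Y'$ has block heights $H$. Take the frame whose intervals have lengths $H_1,\dots,H_{k/\ell}$. By admissibility, its height is at most $(1-\kappa)k/(2\delta)$.

We realize the decoupled model for this frame on the present probability space. Let $i$ be the $j$-th position of its run. Put a $1$ in the $\rho$-th row and $c$-th column of $A_i$ if and only if $\Pi_i$ has a point $(x,y)$ with $[y]=\rho$ and $\lceil x/\delta\rceil+j=c$. Given $\tau$, these arrays have the required law.

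Suppose that some consistent input has block heights $H$. By (4.2) and consistency, the rows of the selected points increase strictly with the value inside each block, and they do not exceed the height of the block. Their columns $\lceil x/\delta\rceil+j$ increase strictly along each run and lie between $1$ and $w$. So $\mathcal E_\tau$ occurs.

Thus the average of $P(\mathcal E_\tau)$ over $\tau\in S_k$ is at least $2e^{-a}$. The patterns outside $G$ contribute at most $e^{-a}$ to this average, so $|G|\ge e^{-a}k!$. $\square$

## 5. Proofs of Lemmas 4 and 5.

**Proof of Lemma 4.** Fix $t>0$. Let $F_j(x)$ be the minimum of $t$ and the least cost of a chain through $\Pi_1,\dots,\Pi_j$ that lies in $(0,x]\times(0,\infty)$. Put $F_0=0$. Then $F_0\le F_1\le\dots\le F_m$, and $F_j(0)=t$ for $j\ge1$.

As $x$ increases, a point of $\Pi_j$ with height $y$ changes $F_j$ to $F_{j-1}+y$ if this is smaller. So $(F_1,\dots,F_m)$ is a Markov jump process in which $F_j$ jumps into $dz\subset(F_{j-1},F_j)$ at rate $dz$.

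Now take a single planar Poisson process. Let $\tilde F_j(x)$ be the minimum of $t$ and the least possible final height of an increasing sequence of $j$ points in $(0,x]\times(0,\infty)$. A point with height $z\in(\tilde F_{j-1},\tilde F_j)$ changes $\tilde F_j$ to $z$. This is Hammersley's process, and it has the same initial state and the same jump rates as $F$. Consequently,
$$
P(\Lambda<t)=P\big((0,m/2)\times(0,t)\text{ contains an increasing sequence of }m\text{ points}\big).
$$
By [13, 17], the longest increasing sequence in a rectangle of large area $A$ has length $(2+o(1))\sqrt A$ in probability. Therefore $\Lambda/m\to\frac12$ in probability.

Taking the lowest point of $\Pi_j$ above the interval $(\frac{j-1}2,\frac j2)$, for each $j$, produces a chain. So $\Lambda$ is at most a sum of $m$ independent exponential variables of mean $2$. This gives uniform integrability of $\Lambda/m$. It also gives $P(\Lambda>4m)\le e^{-m}Ee^{\Lambda/4}\le(2/e)^m$. $\square$

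**Proof of Lemma 5.** Write $\epsilon=5h$. Choose $h$ to be a power of $2$ so small that $4e^{3/2}\epsilon^{1/20}<1$.

We first consider chains through $m'$ clouds, where $m'\in\{m-2,m-1,m\}$ and the width of the strip is still $m/2$. Describe such a chain by its heights $y_j$ and its gaps $\xi_j=x_j-x_{j-1}$. If its cost is at most $m$, then $\exp(\frac32m-\sum\xi_j-\sum y_j)\ge1$. Hence the expected number of chains of cost at most $m$, for which at least $m/20$ of the $2m'$ numbers $\xi_j,y_j$ are at most $\epsilon$, is bounded by
$$
4^me^{3m/2}\epsilon^{m/20}\to0 .
$$
By Lemma 4, the optimal chain has cost at most $m$ with probability tending to one. So, for large $m$, the optimal chain through $m'$ clouds satisfies
$$
\sum_{j\le m'}\big(P(y_j\le\epsilon)+P(\xi_j\le\epsilon)\big)\le\frac m{10}. \tag{5.1}
$$
Taking $m'=m$ proves part (i).

For part (ii), fix $p\le m-2$, and condition on all the clouds except $\Pi_p$ and $\Pi_{p+1}$. Call a chain through these $m-2$ clouds *reduced*. Let $\Phi_*$ be the cost of the optimal reduced chain, and let $J$ be its $p$-th gap, viewed as an interval. Let $\Phi(x)$ be the least cost of a reduced chain whose first $p-1$ points lie to the left of $x$ and whose other points lie to the right of $x$. Then $\Phi\ge\Phi_*$, with equality on $J$. Define
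$$
\mathcal R=\{(x,y):y>0,\ \Phi(x)+y\le\Phi_*+\epsilon\}\supset J\times(0,\epsilon).
$$
A full chain that uses a point $(x,y)$ of $\Pi_p$ or $\Pi_{p+1}$ has cost at least $\Phi(x)+y$.

Suppose that $|J|\ge\epsilon$, and choose consecutive intervals $J_1<J_2<J_3<J_4$ of length $\epsilon/4$ inside $J$. Consider the event that

- $\Pi_p\cap\mathcal R$ consists of one point $u\in J_1\times(4h,5h)$ and one point $u'\in J_3\times(0,h)$, and
- $\Pi_{p+1}\cap\mathcal R$ consists of one point $v\in J_2\times(0,h)$ and one point $v'\in J_4\times(2h,3h)$.

Its conditional probability is $(\epsilon h/4)^4e^{-2|\mathcal R|}$.

On this event, adding $u'$ and $v'$ to the optimal reduced chain gives a full chain of cost less than $\Phi_*+4h$. A full chain that uses $u$, or a point of $\Pi_p\cup\Pi_{p+1}$ outside $\mathcal R$, costs more than $\Phi_*+4h$. No chain uses both $u'$ and $v$, since $v$ lies to the left of $u'$. So the optimal chain consists of $u'$, $v'$ and the optimal reduced chain, and the points $u,v$ satisfy (4.1). By Jensen's inequality,
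$$
P(p\text{ is movable})\ge(\epsilon h/4)^4\alpha_p^2,\qquad\text{where }\ \alpha_p=E\big[e^{-|\mathcal R|}\,;\,|J|\ge\epsilon\big]. \tag{5.2}
$$

It remains to bound $\alpha_p$ from below. We have $Ee^{-|\mathcal R|}=P(\Pi_p\cap\mathcal R=\emptyset)$, so
$$
\alpha_p\ge1-P(\Pi_p\cap\mathcal R\ne\emptyset)-P(|J|<\epsilon).
$$
Suppose that $\Pi_p$ meets $\mathcal R$. Then the optimal chain through the $m-1$ clouds other than $\Pi_{p+1}$ has cost at most $\Phi_*+\epsilon$. Its cost is also at least $\Phi_*$ plus its $p$-th height. So its $p$-th height is at most $\epsilon$.

Applying (5.1) with $m'=m-1$ and with $m'=m-2$, we obtain
$$
\sum_{p\le m-2}\alpha_p\ge m-2-\frac m5\ge\frac m2 .
$$
Hence $\sum_p\alpha_p^2\ge m/4$, and part (ii) follows from (5.2) with $c_1=\frac14(\epsilon h/4)^4$. $\square$
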